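\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title{Pencils on maximal curves and\\ Van der Geer--Van der Vlugt curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an $\F_{q^2}$-maximal curve of genus $g$ with a separable map of degree $m$ to the line. We show that $2g/(mq)$ is within $4/\sqrt m$ of $0$ or of the reciprocal of an integer. If $g>(m/4+\sqrt m)q$, then $X$ is a fibre product of Van der Geer--Van der Vlugt curves or the curve $y^q+y=x^m$. The constant $1/4$ is optimal.
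\end{abstract}

\section{Introduction}

Fix a prime $p$, a power $q$ of $p$, and an algebraic closure $\F$ of $\F_{q^2}$. A smooth projective geometrically connected curve $X$ of genus $g$ over $\F_{q^2}$ is called maximal if
\[
|X(\F_{q^2})|=q^2+1+2gq .
\]
The curves $y^p-y=xR(x)$ with $R$ additive, studied by Van der Geer and Van der Vlugt \cite{GV}, are a basic source of examples. Takeuchi and Tsushima \cite{TT} express their Frobenius eigenvalues by Gauss sums and deduce sufficient conditions for maximality. We consider the converse problem: which covers of the line can be maximal?

Two families play a special role. For a separable additive polynomial $A\in\F_{q^2}[y]$ of degree $m\mid q$, and for an integer $m\mid q+1$, respectively, we consider the smooth projective curves
\begin{align*}
X_A&\colon A(y)=x^{q+1}, & 2g&=(m-1)q,\\
Y_m&\colon y^q+y=x^m, & 2g&=(m-1)(q-1).
\end{align*}
Over $\F$, the curve $X_A$ is a fibre product of Van der Geer--Van der Vlugt curves $y^p-y=cx^{q+1}$. Both families contain the Hermitian curve $Y_{q+1}$.

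Maximal curves of very large genus are well understood. R\"uck and Stichtenoth \cite{RS} showed that the Hermitian curve is the only one of genus $q(q-1)/2$. Fuhrmann and Torres \cite{FT} proved the Stichtenoth--Xing conjecture that all the others satisfy $g\le (q-1)^2/4$. Recently, Ma and Wang \cite{MW} showed for $q\ge125$ that a maximal curve is a Galois quotient of the Hermitian curve once its genus exceeds a certain threshold. When $q$ is a cube, this threshold is the genus of the Giulietti--Korchm\'aros curve, about $q^{5/3}/2$. Other results concern curves close to Castelnuovo's bound for the linear system $|(q+1)P_0|$, where $P_0$ is a rational point. These include \cite{FGT}, \cite{AG}, \cite{KT2}, and Tafazolian's proof \cite{Ta} of a conjecture of Korchm\'aros and Torres.

We compare the genus with the degree of an arbitrary pencil instead. No assumption is made on the dimension of $|(q+1)P_0|$, on Weierstrass semigroups or on automorphisms. The result has content as soon as $g$ is a large constant multiple of $q$.

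\begin{theorem}\label{m1}
Let $X$ be a maximal curve over $\F_{q^2}$ of genus $g\ge1$. Let $\pi\colon X_{\F}\to\PP^1_{\F}$ be a separable morphism of degree $m$. Then one of the following holds.
\begin{itemize}
\item[{\rm (1)}] The curve $X$ is $\F_{q^2}$-isomorphic to some $X_A$ with $\deg A=m\mid q$, or to $Y_m$ with $m\mid q+1$.
\item[{\rm (2)}] There is an integer $e$ with $2\le e<\sqrt m$ and
\[
\frac me-2\le\frac{2g}q<\frac me+e+2\sqrt m-3 .
\]
\item[{\rm (3)}] We have $2g/q\le4\sqrt m-2$.
\end{itemize}
In particular, $2g/(mq)$ and $|X(\F_{q^2})|/(mq^2)$ lie within $4/\sqrt m$ of the set $\{1,\frac12,\frac13,\dots\}\cup\{0\}$.
\end{theorem}

The first gap in this set gives a theorem of Stichtenoth--Xing type in every degree. For $m=q$, it is the gap of \cite{FT} up to a term of lower order.

\begin{theorem}\label{m2}
In the situation of Theorem \ref{m1}, assume that
\[
g>\Bigl(\frac m4+\sqrt m\Bigr)q .
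\]
Then (1) holds. The constant $1/4$ cannot be lowered.
\end{theorem}

For Artin--Schreier covers, we obtain an inverse theorem for Weil's bound on exponential sums. Let $\psi$ be a non-trivial character of $\F_p$.

\begin{corollary}\label{m3}
Let $W\subset\F_{q^2}[x]$ be an $\F_p$-subspace with $m>1$ elements. Assume that every non-zero $f\in W$ has degree prime to $p$ and satisfies
\[
\sum_{x\in\F_{q^2}}\psi\bigl(\Tr_{\F_{q^2}/\F_p}f(x)\bigr)=(\deg f-1)q .
\]
Put $w:=(mq)^{-1}\sum_{f\in W\setminus\{0\}}(\deg f-1)$.
\begin{itemize}
\item[{\rm (1)}] The number $w$ lies within $4/\sqrt m$ of $\{1,\frac12,\frac13,\dots\}\cup\{0\}$.
\item[{\rm (2)}] If $w>\frac12+\frac2{\sqrt m}$, then every non-zero $f\in W$ has degree $q+1$, and the fibre product of the curves $y^p-y=f(x)$ is some $X_A$.
\end{itemize}
\end{corollary}

We explain the method. By Korchm\'aros and Torres \cite{KT1}, the curve $X$ embeds in a projective space whose points also parametrize divisors on a Frobenius twist of $X$. The key observation is that the discriminant of these divisors has degree $2g+2q$ and vanishes to order at least $q$ along $X$. This bounds the number of points in which another curve can meet $X$ (Proposition \ref{disc}). The integer $e$ is the least degree of a curve containing the generic fibre of $\pi$. These curves sweep out a surface, and the same bound shows that this surface has large degree. A count in the style of Castelnuovo then bounds $g$ from above. For $e=1$, an exact identity of divisors determines $X$; this is carried out in Appendix \ref{app}.

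Theorem \ref{m1} falls short of a full classification. In case (2) we determine the genus only up to the stated error, and we do not identify the curves.

\section{The Hermitian embedding}

Let $X$ be a maximal curve of genus $g\ge1$. Unless otherwise stated, we work over $\F$. We put
\[
d:=q+1,\qquad \tau:=\frac{2g}q+2 .
\]
Let $\Phi\colon X\to X$ be the Frobenius morphism relative to $\F_{q^2}$, and let $X':=X^{(q)}$. We have $\Phi=\rho'\circ\rho$, where $\rho\colon X\to X'$ and $\rho'\colon X'\to X$ are the relative Frobenius morphisms of degree $q$. For $P_0\in X(\F_{q^2})$ and every $P\in X(\F)$, we have
\begin{equation}\label{fund}
qP+\Phi(P)\sim dP_0
\end{equation}
by \cite[Corollary 1.2]{FGT}. The line bundles $\cL:=\cO_X(dP_0)$ and $\cL':=\cO_{X'}(d\rho(P_0))$ are therefore independent of $P_0$.

On $X'\times X$, consider the curves
\[
\Gamma_1:=\{(\rho(Q),Q)\mid Q\in X\},\qquad \Gamma_2:=\{(u,\rho'(u))\mid u\in X'\}.
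\]
The divisor $\Gamma_1+\Gamma_2$ restricts to $qP+\Phi(P)$ on $\{\rho(P)\}\times X$, and to $q\rho(P)+\rho(\Phi(P))$ on $X'\times\{\Phi(P)\}$. By \eqref{fund} and the seesaw principle, it is the divisor of a section
\[
B\in H^0(X',\cL')\otimes H^0(X,\cL).
\]
Let $V'$ and $V$ be the smallest subspaces such that $B\in V'\otimes V$. Then $B$ identifies $V^\vee$ with $V'$. Let $\PP$ be the projective space of lines in $V^\vee$. Each point $z\in\PP$ defines an effective divisor $D_z$ of degree $d$ on $X'$.

The following lemma is a form of the embedding theorem of \cite{KT1}. We include the short proof.

\begin{lemma}\label{emb}
The space $V$ defines a closed immersion $X\hookrightarrow\PP$ of degree $d$. For $Q=\Phi(P)\in X$, we have $D_Q=q\rho(P)+\rho(Q)$.
\end{lemma}
\begin{proof}
The divisors $qP+\Phi(P)$ have no common point, so $V$ defines a morphism. The formula for $D_Q$ was noted above. Since $D_Q$ determines $Q$, the morphism is injective.

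Suppose that its differential vanishes at $Q$. Then $\Gamma_1+\Gamma_2$ is a constant family of divisors over the first-order neighbourhood $\Spec\F[s]/(s^2)$ of $Q$. In suitable local parameters at $(\rho(P),Q)$, its equation is $u^q-s$ if $P\ne Q$, and $(u^q-s)(u-s^q)$ if $P=Q$. Modulo $s^2$, these are $u^q-s$ and $u^{q+1}-su$. Neither defines a constant family.
\end{proof}

We regard $X$ as a curve in $\PP$. Let $U\subset\PP$ be the open set of points $z$ for which $D_z$ is reduced. Note that $U\cap X=\emptyset$.

\begin{proposition}\label{disc}
Let $C\subset\PP$ be a reduced curve each of whose components meets $U$. Then $|C\cap X|\le\tau\deg C$.
\end{proposition}
\begin{proof}
We may assume that $C$ is irreducible. Let $\widetilde C$ be its normalization. The divisors $D_z$ are cut out by a section $b$ of $\cL'\boxtimes\cO(1)$ on $X'\times\widetilde C$. The first jet of $b$ along $X'$ is a section of the rank two bundle $J^1(\cL')\boxtimes\cO(1)$. It vanishes at $(u,z)$ exactly when $u$ is a multiple point of $D_z$. Since $C$ meets $U$, its zero scheme is finite. The length of this scheme is the second Chern number
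\[
\deg J^1(\cL')\cdot\deg C=(2g-2+2d)\deg C=q\tau\deg C .
\]
Let $z\in\widetilde C$ lie over a point of $X$. By Lemma \ref{emb}, the divisor $D_z$ has a point of multiplicity $q$ or $q+1$. As $p\mid q$, both $b(\cdot,z)$ and its derivative vanish there to order at least $q$. This point contributes at least $q$ to the length, and the claim follows.
\end{proof}

\section{Evaluation of the genus}

\subsection{The generic fibre}

Let $\pi\colon X\to\PP^1$ be separable of degree $m$. Let $K$ be the function field of $\PP^1$, with algebraic closure $\overline K$. The generic fibre of $\pi$ is a closed point $Z\subset\PP_K$. The scheme $Z_{\overline K}$ consists of $m$ reduced points, conjugate over $K$.

Let $h$ be the Hilbert function of $Z$, and put $h'(j):=h(j)-h(j-1)$. Let $j_0\le m-1$ be the least integer with $h(j_0)=m$. Let $e$ be the least degree of an integral curve in $\PP_K$ containing $Z$. Since $Z\subset X_K$, we have $e\le d$.

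We use the theorems of Macaulay and Gotzmann in the following form (\cite[Theorems 4.2.10 and 4.3.3]{BH}). Let $J$ be a homogeneous ideal of a polynomial ring $R$ with $\dim(R/J)_j=a\le j$. Then $\dim(R/J)_{j+1}\le a$. If equality holds and $J$ is generated in degrees at most $j$, then $\dim(R/J)_i=a$ for all $i\ge j$. The way we apply them in the next lemma follows Bigatti, Geramita and Migliore \cite{BGM}.

\begin{lemma}\label{hilb}
For every integer $s$ with $1\le s\le e$, we have $j_0\le m/s+s-2$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{dec}
1\le h'(j)\le\min(j,e-1)\quad\Longrightarrow\quad h'(j+1)<h'(j).
\end{equation}
Let $R$ be the homogeneous coordinate ring of $\PP_K$, and let $I$ be the ideal of $Z$. For a linear form $\ell\notin I$, the Hilbert function of $R/(I,\ell)$ is $h'$. Put $a:=h'(j)$. By Macaulay's theorem, $h'(j+1)\le a$. Suppose that equality holds.

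Let $J$ be the ideal generated by $I_j$. The ring $R/(J,\ell)$ has dimension $a$ in degree $j$, and at least $a$ in degree $j+1$. Hence it has dimension $a$ in all degrees $i\ge j$. It follows that
\begin{equation}\label{upper}
\dim(R/J)_i\le h(j)+a(i-j)\le m+a(i-a)\qquad(i\ge j).
\end{equation}
Taking $\ell$ general, we also see that $J$ defines a scheme of dimension one, whose purely one-dimensional part $C$ has degree $a$. A general hyperplane section of $C$ has Hilbert function at least $\min(i+1,a)$. So the Hilbert function of $C$ is at least $a(i+1)-a(a-1)/2$. If $Z\not\subset C$, then for large $i$ we get
\[
\dim(R/J)_i\ge m+a(i+1)-\frac{a(a-1)}2,
\]
which contradicts \eqref{upper}. Thus $Z\subset C$, which contradicts $a<e$. This proves \eqref{dec}.

Let $0\le j\le j_0$. If $h'(j)<\min(s,j+1)$, then by \eqref{dec} the function $h'$ decreases strictly from $j$ on, until it vanishes at $j_0+1$. In all cases, therefore,
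\[
h'(j)\ge\min(s,\,j+1,\,j_0-j+1).
\]
Summing over $j$ gives $m\ge s(j_0+1)-s(s-1)$.
\end{proof}

Let $\cF_j$ be the image of $\Sym^jV\otimes\cO_{\PP^1}\to\pi_*\cL^j$. It is a globally generated vector bundle of rank $h(j)$. In particular, $\deg\cF_j\ge0$.

\begin{lemma}\label{rr}
For $j_0\le j\le m-1$, we have $g\le jq-\deg\cF_j$.
\end{lemma}
\begin{proof}
The bundles $\cF_j\subset\pi_*\cL^j$ have the same rank. By the Riemann--Roch theorem,
\[
\deg\cF_j\le\deg\pi_*\cL^j=jd+1-g-m\le jq-g.\qedhere
\]
\end{proof}

\begin{corollary}\label{large}
If $e\ge\sqrt m$ or $m=2$, then $2g/q\le4\sqrt m-2$.
\end{corollary}
\begin{proof}
If $e\ge\sqrt m$, then Lemma \ref{hilb} with $s=\lceil\sqrt m\rceil$ gives $j_0\le2\sqrt m-1$. The same bound holds if $m=2$, since then $j_0=1$. Now apply Lemma \ref{rr} with $j=j_0$.
\end{proof}

\subsection{The surface attached to the pencil}

In this subsection, we assume that
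\begin{equation}\label{ass}
2g/q>4\sqrt m-2 .
\end{equation}
Then $e^2<m$ by Corollary \ref{large}. Since $q\ge e-1$, we also have
\begin{equation}\label{gen}
g>(2e-1)q\ge\frac{(e-1)(e-2)}2 .
\end{equation}
We fix an integral curve $C\subset\PP_K$ of degree $e$ containing $Z$. Let $C_1,\dots,C_c$ be the irreducible components of $C_{\overline K}$, with their reduced structures. They are conjugate over $K$, so they have a common degree $e_1$, and $ce_1\le e$. Each contains at least $m/c>ee_1$ points of $Z_{\overline K}$.

\begin{lemma}\label{proj}
\begin{itemize}
\item[{\rm (1)}] The curve $C$ is geometrically reduced.
\item[{\rm (2)}] A general three-dimensional subspace $V_0\subset V$ defines a finite birational morphism from $C$ onto a plane curve $C_0$ of degree $e$, injective on $Z_{\overline K}$.
\item[{\rm (3)}] The curve $C$ is smooth at $Z$.
\end{itemize}
\end{lemma}
\begin{proof}
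We show (1). By B\'ezout's theorem, a form of degree $e$ over $\overline K$ vanishes on $Z_{\overline K}$ if and only if it vanishes on $\bigcup_iC_i$. Since $Z_{\overline K}$ is reduced, the space of these forms is $I_e\otimes_K\overline K$. A reduced curve of degree at most $e$ is cut out by forms of degree $e$ as a set, and as a scheme at its smooth points; one uses the cones over its plane projections (\cite[proof of Theorem 1]{Mu}). Thus the $K$-scheme defined by $I_e$ has support $C$ and is generically smooth. This proves (1).

By (1), the properties in (2) hold on a dense open subset of the Grassmannian over $\overline K$. The $\F$-points of the Grassmannian are Zariski dense, so (2) follows.

The curve $C_{0,\overline K}$ has at most $e(e-1)/2<m$ singular points. The images of the points of $Z_{\overline K}$ are distinct and conjugate, so they are all smooth. Finally, $C\to C_0$ is an isomorphism over the smooth locus. This proves (3).
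\end{proof}

Let $S$ be the closure of $C$ in $\PP\times\PP^1$, and let $\lambda\colon S\to\PP$ be the projection. The integral surface $S$ contains the graph of $\pi$, which we identify with $X$. By Lemma \ref{proj}(3), it is regular at the generic point $Z$ of $X$.

\begin{lemma}\label{sep}
The image $\lambda(S)$ meets $U$. In particular, it is a surface.
\end{lemma}
\begin{proof}
The local ring $\cO$ of $S$ at $Z$ is a discrete valuation ring. The divisors $D_{\lambda(z)}$ form a divisor $\Sigma$ on the regular scheme $X'\times\Spec\cO$, finite and flat of degree $d$ over $\cO$. Its special fibre is reduced and consists of the generic points of $\Gamma_1$ and $\Gamma_2$. These have degrees $1$ and $q$.

Suppose that $\Sigma$ is not integral. Then it has a component of degree one over $\cO$. This is the graph of a rational map $r\colon S\dashrightarrow X'$ which is defined at $Z$ and agrees with $\rho$ there. The curve $C_1$ contains at least two points of $Z_{\overline K}$, and $\rho$ is injective on geometric points. So $r$ induces a non-constant map $C_1\dashrightarrow X'_{\overline K}$. But $C_1$ has geometric genus at most $(e-1)(e-2)/2$, contrary to \eqref{gen}.

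Hence $\Sigma$ is integral. It is \'etale over $\cO$ at the point of degree one, so its generic fibre is \'etale. This means that $\lambda(S)$ meets $U$. Since $\lambda(S)$ is irreducible and contains $X$, which is disjoint from $U$, it is a surface.
\end{proof}

Let $\delta$ be the self-intersection number of $\lambda^*\cO(1)$ on $S$. By Lemma \ref{sep}, we have $\delta\ge\deg\lambda(S)$.

\begin{corollary}\label{low}
We have $m\le\tau e$ and $d\le\tau\delta$.
\end{corollary}
\begin{proof}
A general fibre of $S\to\PP^1$ has degree $e$ and contains $m$ distinct points of $X$. A general hyperplane section of $\lambda(S)$ has degree at most $\delta$ and contains $d$ distinct points of $X$. By Lemma \ref{sep}, every component of either curve meets $U$. We apply Proposition \ref{disc} to both.
\end{proof}

\begin{lemma}\label{deg}
If $e\le j<m/e$ and $i\ge j$, then $\deg\cF_i\ge\delta\binom{j-e+2}2$.
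\end{lemma}
\begin{proof}
Take $V_0$ as in Lemma \ref{proj}(2) and without base points on $\lambda(S)$. It defines a birational morphism from $S$ onto an integral hypersurface $\Psi=0$ in $\PP^2\times\PP^1$. By the projection formula, $\Psi$ has bidegree $(e,\delta)$. Let $\mathcal G$ be the image of $\Sym^jV_0\otimes\cO_{\PP^1}$ in $\pi_*\cL^j$. We claim that
\[
0\to\Sym^{j-e}V_0\otimes\cO_{\PP^1}(-\delta)\xrightarrow{\ \Psi\ }\Sym^jV_0\otimes\cO_{\PP^1}\to\mathcal G\to0
\]
is exact. Since $je<m$, a form of degree $j$ over $K$ vanishing on the image of $Z$ is divisible by $\Psi$, by B\'ezout's theorem. So the sequence is exact at the generic point. The cokernel of $\Psi$ is locally free, because $\Psi$ is irreducible and so vanishes identically on no fibre $\PP^2\times\{t\}$. The claim follows, and hence $\deg\mathcal G=\delta\binom{j-e+2}2$.

Multiplication by $v^{i-j}$, for a non-zero $v\in V$, embeds $\mathcal G$ in $\cF_i$. The quotient is a globally generated coherent sheaf on $\PP^1$, so its degree is non-negative.
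\end{proof}

\begin{proposition}\label{up}
If $e\ge2$, then $\tau<m/e+e-1+2\sqrt m$.
\end{proposition}
\begin{proof}
Put $\mu:=m/e>e$, $j:=\lceil\mu\rceil-1$ and $i:=\lfloor\mu\rfloor+e-2$. Then $e\le j<\mu$ and $j\le i\le m-1$. Lemma \ref{hilb} with $s=e$ gives $j_0\le i$. By Corollary \ref{low}, we have $\delta\ge q/\tau$. Hence Lemmas \ref{rr} and \ref{deg} give
\[
g\le iq-\delta\binom{j-e+2}2\le(\mu+e-2)q-\frac{(\mu-e)^2}{2\tau}\,q .
\]
Substituting $g=(\tau-2)q/2$, we obtain
\[
\tau^2-2(\mu+e-1)\tau+(\mu-e)^2\le0 .
\]
Therefore $\tau\le\mu+e-1+\sqrt{(2\mu-1)(2e-1)}<\mu+e-1+2\sqrt m$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{m1}]
Assume that (3) fails, so that \eqref{ass} holds. By Corollary \ref{large}, we have $m\ge3$ and $e<\sqrt m$. If $e\ge2$, then Corollary \ref{low} and Proposition \ref{up} give (2). If $e=1$, then Proposition \ref{line} gives (1). The last assertion is checked in each case, using $|X(\F_{q^2})|/q^2=2g/q+1+q^{-2}$.
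\end{proof}

\begin{example}\label{ex}
Every number $1/e$ is needed in Theorem \ref{m1}. Let $m\mid q$ and $e\mid q+1$. The quotient of the Hermitian curve by a group of $q/m$ translations $y\mapsto y+c$ is a maximal curve $X_A$ with $\deg A=m$. Its quotient
\[
A(y)=x^{(q+1)/e}
\]
is again maximal. On this curve $x$ is separable of degree $m$, and $2g=(m-1)\bigl((q+1)/e-1\bigr)$. Take $p\equiv-1\pmod e$, let $q$ run through the odd powers of $p$, and let $m\to\infty$. Then $2g/(mq)\to1/e$.
\end{example}

\begin{proof}[Proof of Theorem \ref{m2}]
The hypothesis says that $2g/q>m/2+2\sqrt m$. For $2\le e<\sqrt m$, we have $m/e+e\le m/2+2$, so (2) is excluded. Since
\[
\frac m2+2\sqrt m-(4\sqrt m-2)=\frac{(\sqrt m-2)^2}2\ge0,
\]
(3) is excluded as well. Example \ref{ex} with $e=2$ shows that $1/4$ is optimal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{m3}]
Let $X$ be the smooth projective curve whose function field is the compositum of the extensions $y^p-y=f(x)$ for $f\in W$. By the hypothesis on the degrees, $x\colon X\to\PP^1$ is a geometrically connected Galois cover of degree $m$, totally ramified at $\infty$. The conductor--discriminant formula gives $2g=\sum_{f\ne0}(\deg f-1)=mqw$. Moreover,
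\[
|X(\F_{q^2})|=1+\sum_{f\in W}\sum_{x\in\F_{q^2}}\psi\bigl(\Tr_{\F_{q^2}/\F_p}f(x)\bigr)=q^2+1+2gq .
\]
If $g=0$, there is nothing to prove. Otherwise, (1) follows from Theorem \ref{m1}.

In case (2), Theorem \ref{m2} applies. Since $m$ is a power of $p$, we get $X\simeq X_A$ and $\sum_{f\ne0}(\deg f-1)=(m-1)q$. Each exponential sum is at most $q^2$, so $\deg f-1\le q$ for each $f\neq0$. Hence equality holds throughout.
\end{proof}

\appendix
\section{Pencils with collinear fibres}\label{app}

We treat the case $e=1$, in which $X$ lies on a scroll. This overlaps with the study of maximal curves on cones and scrolls in \cite{FGT}, \cite{AG}, \cite{KT2} and \cite{Ta}, and we claim no priority for it. We need the statement for the possibly incomplete system $V$, so we give a direct proof.

\begin{proposition}\label{line}
Assume that $e=1$ and $m\ge3$. Then Theorem \ref{m1}(1) holds.
\end{proposition}

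Suppose first that $m\ge q$. A general fibre of $\pi$ consists of $m\le d$ points on a line. If $\dim\PP\ge3$, the hyperplanes through this line cut out a moving linear system of degree at most one, contrary to $g\ge1$. Hence $X$ is a smooth plane curve of degree $q+1$, and so has genus $q(q-1)/2$. By \cite{RS}, it is the Hermitian curve. As $m\in\{q,q+1\}$, the proposition holds in this case. From now on, we assume that
\[
3\le m\le q-1 .
\]

\subsection{Ramification of $\pi$}

The bundle $\mathcal E:=\cF_1$ has rank two. Let $n$ be its degree. The map $\pi^*\mathcal E\to\cL$ is surjective; let $\mathcal N$ be its kernel. By Lemma \ref{emb}, the corresponding morphism $X\to\PP(\mathcal E)$ is a closed immersion.

Pulling back $B$ by $\rho$ gives a section of $\cL^q\otimes V$ on $X$. Its value at $P$ is an element $s_P\in V$, defined up to a scalar, with divisor $qP+\Phi(P)$. Since $s_P(P)=0$, the image of this section in $\cL^q\otimes\pi^*\mathcal E$ is a section $\gamma$ of $\cL^q\otimes\mathcal N$. This line bundle has degree $q^2-1+mn$. If $\gamma(P)=0$, then $s_P$ maps to zero in the fibre of $\pi_*\cL$ at $\pi(P)$. Thus
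\begin{equation}\label{zero}
\gamma(P)=0\quad\Longrightarrow\quad\pi^*(\pi(P))\le qP+\Phi(P).
\end{equation}

Let $Y\to\PP^1$ be the Galois closure of $\pi$, and let $f_1,\dots,f_m\colon Y\to X$ be the morphisms over $\PP^1$. Let $\Delta\subset X\times X$ be the diagonal. For $i\ne1$, we define effective divisors on $Y$ by
\[
\Delta_i:=(f_1,f_i)^*\Delta,\qquad\Theta_i:=(\Phi\circ f_1,f_i)^*\Delta .
\]

\begin{lemma}\label{id}
For $i\ne1$, we have $\deg\Delta_i=(2d-mn)\deg f_1$. The section $\gamma$ is non-zero, and
\begin{equation}\label{key}
f_1^*\operatorname{div}(\gamma)=(q-1)\Delta_i+\Theta_i .
\end{equation}
\end{lemma}
\begin{proof}
Consider the composite
\[
\beta\colon f_1^*\mathcal N\to f_1^*\pi^*\mathcal E=f_i^*\pi^*\mathcal E\to f_i^*\cL .
\]
Its divisor is the coincidence divisor of the two maps $Y\to\PP(\mathcal E)$. As $X\to\PP(\mathcal E)$ is a closed immersion, this divisor is $\Delta_i$. This gives the degree of $\Delta_i$. By construction, $\beta\cdot f_1^*\gamma=(\rho\circ f_1,f_i)^*B$. The right-hand side has divisor $q\Delta_i+\Theta_i$.
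\end{proof}

\begin{lemma}\label{ram}
The map $\pi$ is totally ramified at some point of $X(\F_{q^2})$. Either $mn=q$ and $2g=(m-1)q$, or $mn=q+1$ and $2g=(m-1)(q-1)$.
\end{lemma}
\begin{proof}
If $\pi$ is unramified at $P$, then $\gamma(P)\ne0$ by \eqref{zero} and $m\ge3$.

Let $P$ be a ramification point. Take $\eta\in Y$ with $f_1(\eta)=P$, and let $\nu$ be the ramification index of $f_1$ at $\eta$. There is $i\ne1$ with $f_i(\eta)=P$, and then $\ord_\eta\Delta_i\ge\nu$. By \eqref{key}, we have $\ord_P\gamma\ge q-1$.

Suppose that $P$ is not totally ramified. By \eqref{zero}, its fibre is $(m-1)P+\Phi(P)$ with $\Phi(P)\ne P$. Take $k$ with $f_k(\eta)=\Phi(P)$. The ramification indices of $f_k$ and $\Phi\circ f_1$ at $\eta$ are $(m-1)\nu$ and $q^2\nu$. So $\ord_\eta\Theta_k=(m-1)\nu$, while $\ord_\eta\Delta_k=0$. Now \eqref{key} gives $\ord_P\gamma=m-1<q-1$, a contradiction.

Thus $P$ is totally ramified. Put $\epsilon_P:=1$ if $P\in X(\F_{q^2})$, and $\epsilon_P:=0$ otherwise. Then $\ord_\eta\Theta_i=\epsilon_P\nu$ for all $i\ne1$. By \eqref{key}, the number $a_P:=\nu^{-1}\ord_\eta\Delta_i\ge1$ is independent of $i$ and $\eta$, and
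\[
\ord_P\gamma=(q-1)a_P+\epsilon_P .
\]
The different exponent of $\pi$ at $P$ is $\nu^{-1}\sum_{i\ne1}\ord_\eta\Delta_i=(m-1)a_P$.

Put $a:=\sum a_P$ and $r:=\sum\epsilon_P$, the sums being over the ramification points. Then $0\le r\le a$. Lemma \ref{id} and the Hurwitz formula give
\[
a=2d-mn,\qquad q^2-1+mn=(q-1)a+r,\qquad 2g=(m-1)(a-2).
\]
The first two equalities imply $r=q(mn-q)+1$. In view of $0\le r\le a$, the triple $(mn,r,a)$ is $(q,1,q+2)$ or $(q+1,q+1,q+1)$.
\end{proof}

\subsection{Equations}

\begin{proof}[Proof of Proposition \ref{line}]
By Lemma \ref{ram}, we may choose the rational point $P_0$ to be totally ramified. The Weierstrass semigroup at $P_0$ contains $m$. It contains $q$ and $q+1$, since $\cL$ is very ample. Comparing numbers of gaps, we see that it equals $\langle m,q+1\rangle$ if $mn=q$, and $\langle m,q\rangle$ if $mn=q+1$. Hence $H^0(X,\cO(dP_0))$ has a basis
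\[
1,x,\dots,x^n,y\in\F_{q^2}(X).
\]
Here $x$ has pole order $m$, and $y$ has pole order $q+1$ or $q$, respectively.

Assume that $mn=q+1$. By \cite[Theorem 2.3]{FGT}, a maximal curve is $\F_{q^2}$-isomorphic to $Y_m$ if $h^0(dP_0)=n+2$ and $m=(q+1)/n$ is a non-gap at a rational point $P_0$. This settles the case.

Assume that $mn=q$. Let $x',y'$ be the functions on $X'$ with $\rho^*x'=x^q$ and $\rho^*y'=y^q$. We expand $B$ in the bases $\{x'^i,y'\}$ and $\{x^i,y\}$. The coefficient of $y$ is the restriction of $B$ to $X'\times\{P_0\}$. As a section of $\cL'$ it has divisor $d\rho(P_0)$, so it is a non-zero constant. The same holds for the coefficient of $y'$. Thus $B=c_1y'+c_2y+G(x',x)$, with $c_1c_2\ne0$ and $G$ a polynomial. Restricting to $\Gamma_1$, we get
\[
c_1y^q+c_2y+G(x^q,x)=0 .
\]
The pole orders of $x$ and $y$ are coprime, so $\F(X)=\F(x,y)$. Hence $\F(X)/\F(x)$ is Galois, and its group acts on $y$ by adding constants.

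Since $|X(\F_{q^2})|=mq^2+1$, the fibre $x=0$ consists of $m$ rational points. Let $P$ be one of them. The function $s_P$ is a non-zero multiple of $y$ plus a polynomial in $x$, and its divisor is $d(P-P_0)$. So we may replace $y$ by a multiple of $s_P$ defined over $\F_{q^2}$. The Galois group then acts by $y\mapsto y+c$, where $c$ runs through a subgroup $M\subset\F$ of order $m$. The elements of $M$ are the values of $y$ on the fibre $x=0$, so $M\subset\F_{q^2}$. The norm $\prod_{c\in M}(y+c)$ is a separable additive polynomial in $y$. By its divisor, it is a constant multiple of $x^{q+1}$. Therefore $X\simeq X_A$ with $\deg A=m$.
\end{proof}

\end{document}
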